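# Non-uniqueness for the porous medium equation with nonlocal pressure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the porous medium equation with fractional pressure can have two nonnegative weak solutions with the same integrable, compactly supported initial datum. There is no forcing term, and both solutions conserve mass, are bounded for positive times and satisfy the usual energy inequalities. The result holds in the whole space and, with the spectral Laplacian, in a ball, provided the dimension is large and the order $s<1$ of the pressure is close to one.

**Contents.** 1. Introduction. 2. Self-similar variables and approximation of the pressure. 3. The limit problem in infinite dimension. 4. An approximate profile. 5. A regularized problem. 6. Existence of two weak solutions via approximation. 7. Appendix.

## 1. Introduction

Let $\Omega$ be either $\mathbb R^N$ or a ball centred at the origin. We consider nonnegative solutions of
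$$
\partial_tu=\operatorname{div}\big(u\,\nabla(-\Delta)^{-s}u^m\big)\quad\text{in }\Omega_T=\Omega\times(0,T),\qquad u(\cdot,0)=u_0, \tag{1.1}
$$
where $m\ge1$ and $0<s<1$. In the whole space $(-\Delta)^{-s}$ is the Riesz potential. In a ball it is the spectral power of the Dirichlet Laplacian, and we require $u=0$ on $\partial\Omega$. The latter is the problem of Nguyen and Vázquez [NV] with $m_1=1$, $m_2=m$ and $f=0$. Our aim is to prove that $u_0$ does not determine the solution.

We first recall what is known. The case $m=1$ was introduced by Caffarelli and Vázquez [CV], and in one dimension by Biler, Karch and Monneau [BKM]. Nonlinear pressures were treated in [BIK]. Existence for nonnegative $L^1$ data, together with the smoothing effect, was proved in [CSV] for $m=1$. The existence theory in bounded domains, up to measure data, is in [NV].

In one dimension, uniqueness for $m=1$ follows from a comparison principle for the integrated equation [BKM]. In several dimensions it is known under regularity assumptions. See [Du], and [JQWZ] for solutions bounded in $B^{2-2s}_{\infty,\infty}$. Uniqueness of weak solutions in several dimensions is posed as an open problem in [CV, CSV, STV], and is still listed as open in [TGJ]. The same question is raised for the bounded-domain model in [NV].

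Non-uniqueness from homogeneous data is a familiar scenario for other equations. It occurs for geometric flows [Il], for the forced Euler and Navier–Stokes equations [Vi, ABC], and for the attractive Keller–Segel system [LP]. The last three works rest on an unstable eigenvalue, as in the programme of [JS]. We use no spectral information. Instead we construct two robust regimes with the same behaviour at infinity.

### Definition and main results

**Definition 1.** A function $u\ge0$ is a weak solution of (1.1) if $u\in L^1\cap L^{m+1}(\Omega_T)$, $(-\Delta)^{-s}u^m\in L^1(0,T;W^{1,1}_{loc})$, $u\nabla(-\Delta)^{-s}u^m\in L^1(\Omega_T)$, and
$$
\iint_{\Omega_T}u\,\big(\partial_t\phi-\nabla(-\Delta)^{-s}u^m\cdot\nabla\phi\big)+\int_\Omega u_0\,\phi(\cdot,0)=0\qquad\forall\phi\in C^1_c(\Omega\times[0,T)).
$$

Such a function is a weak solution in the sense of [NV] when $\Omega$ is a ball, and in the sense of [CSV] when $\Omega=\mathbb R^N$ and $m=1$.

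**Theorem 1.** *Let $m\ge1$. There is $N_0(m)$, and for each $N\ge N_0$ there is $s_0(m,N)<1$, such that the following holds for $s_0<s<1$ and $T>0$.*

*There exist a datum $u_0\ge0$ and two weak solutions $u^0,u^1$ of (1.1) with*
$$u^0(t)\ne u^1(t)\qquad\text{for every }t\in(0,T].$$
*The datum has compact support in $\Omega$, is smooth away from the origin, and near the origin is homogeneous of degree $-a$ for some $a<N$. With $\beta=m+(2-2s)/a$, both solutions have the following properties.*

**(I)** *The support stays in a compact subset of $\Omega$, and $\int u(t)=\int u_0$.*

**(II)** *Smoothing effect:*
$$u(x,t)\le C\min\{t^{-1/\beta},|x|^{-a}\},\qquad |\nabla(-\Delta)^{-s}u^m|\le Ct^{-1+1/(a\beta)}.$$

**(III)** *$|u(x,t)-u_0(x)|\le Ct^{1/(a\beta)}|x|^{-a-1}$. In particular, $u(t)\to u_0$ in $L^q$ as $t\to0$ for $1\le q<N/a$.*

**(IV)** *For $q>1$, almost every $t_1>0$ (also $t_1=0$ if $q<N/a$) and every $t_2>t_1$,*
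$$
\int u^q(t_2)+\frac{4mq(q-1)}{(m+q)^2}\int_{t_1}^{t_2}\!\!\int\big|(-\Delta)^{\frac{1-s}2}u^{\frac{m+q}2}\big|^2\le\int u^q(t_1).
$$

Restarting the two solutions at times $t_k\to0$ gives a consequence for bounded data.

**Corollary 2.** *For these parameters there are pairs of bounded weak solutions, with a common mass and a common compact support bound, whose initial data tend to each other in $L^1$ and whose values at a fixed positive time have different weak limits. Hence there is no stability estimate in $L^1$ or in a Wasserstein distance whose modulus depends only on the mass and the support.*

The datum in Theorem 1 is unbounded at one point. We do not settle uniqueness for bounded data.

**Idea of the proof.** In self-similar variables, mass drifts in from infinity along the cones that support $u_0$. We use two cones. The first, the *carrier*, produces a pressure with a saddle and a local minimum, both located in the vacuum. We call the minimum the *trap*. The second cone, the *feed*, is very thin and is aimed just beside the stable manifold of the saddle.

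If the trap is empty, the feed misses it, and it stays empty. If the trap is occupied, its repulsion pushes the feed across the stable manifold, onto a path that ends in the trap, and it stays occupied. This is the feedback of Kelvin's water dropper.

Several ingredients are classical.

- For $s=1$ the density obeys a logistic equation along trajectories [LZ, BLL]. The limit $s\to1$ was studied in [SV].
- The Laplacian in many symmetric variables approximates the heat operator [Pe, Da].
- The heat flow can create critical points [Dam].
- Averages of controls can be realized by fast oscillation [Yo].

The regularization of the pressure is taken from [NV].

**Some notations.** A function is *symmetric* if it is invariant under rotations of $y=(x_3,\dots,x_N)$. We call $\sigma=|y|^2/(2N)$ the *level* of $x$. The area of a sphere of level $\sigma$ is
$$A(\sigma)=|S^{N-3}|(2N\sigma)^{(N-3)/2},$$
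which equals $N^{O(1)}(4\pi e\sigma)^{N/2}$ for fixed $\sigma$. Constants $c,C$ do not depend on $N$, while $C_N$ may. A quantity is *negligible* if it is $O(N^{-20m})$. We always assume $7/8\le s<1$.

## 2. Self-similar variables and approximation of the pressure

After a dilation we may assume $\overline{B_4}\subset\Omega$. The kernel of $(-\Delta)^{-s}$ is the Riesz kernel minus a function $H(x,x')$, with $H=0$ in the whole space. By the semigroup formula, $H$ is smooth in $\Omega\times\Omega$, with local bounds uniform in $s$. Our solutions will be supported in $B_3$, so we cut $H$ off radially between $B_3$ and $B_4$ in both variables.

Given a small $\delta>0$, put
$$
\nu=\frac1a=\frac{1+\delta}N,\qquad t=\frac{e^{\beta\tau}}\beta,\qquad u(x,t)=e^{-\tau}\rho(e^{-\nu\tau}x,\tau). \tag{2.1}
$$
For $0<\varepsilon<1$ we replace the Riesz potential by
$$K=\int_0^\infty k(r)e^{r\Delta}dr,\qquad k(r)=\frac{\max\{r,\varepsilon\}^{s-1}}{\Gamma(s)}\le\max\{1,r^{-1/8}\}.$$
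Up to normalization, $-\Delta K$ is the whole-space version of the operator $\mathcal L_\varepsilon^{1-s}$ of [NV]. If $G_r$ denotes the heat kernel, then
$$-\Delta Kf(x)=\int(f(x)-f(x+z))J_\varepsilon(z)\,dz,\qquad J_\varepsilon=\frac{1-s}{\Gamma(s)}\int_\varepsilon^\infty G_r\,r^{s-2}dr .$$

The regularized equation is
$$
\partial_\tau\rho+\operatorname{div}(\rho v)=-\delta\rho,\qquad v=-\nabla p-\nu x,\qquad p=Kw+p_\Omega,\qquad w=\rho^m, \tag{2.2}
$$
where $p_\Omega=-e^{(N-2s)\nu\tau}\int H(e^{\nu\tau}x,e^{\nu\tau}x')w(x')dx'$. Along a trajectory $\dot X=v(X,\tau)$ we have
$$\dot\rho=\rho(1+\Delta p),\qquad \dot w=mw(1+\Delta p). \tag{2.3}$$

The kernel of $K$ is $k(0)$ times the Newtonian kernel plus a smooth kernel with bounded derivatives. The particle-trajectory method ([MB, Ch. 4], [BLL]) therefore gives a unique Lipschitz solution for each compactly supported Lipschitz datum $\rho\ge0$. It is global, because (2.3) bounds $\rho$ on finite intervals, and the usual logarithmic estimate of $D^2p$ then bounds $\nabla\rho$. Symmetry is preserved.

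We solve (2.2) on an interval $[\tau_0,\tau_1]$. The symbol $o(1)$ refers to the limit $(s,\varepsilon,\tau_1)\to(1,0,-\infty)$ **at fixed $N$**, uniformly in $\tau_0\le\tau\le\tau_1$. Our solutions will satisfy $w\le2$ and $\int\rho\le C_Ne^{-\delta\tau}$. Since $p_\Omega$ vanishes for $|x|\ge4e^{-\nu\tau}$, this gives
$$|\nabla p_\Omega|+|D^2p_\Omega|\le o(1)(1+|x|)^{-1}. \tag{2.4}$$

**Lemma 1.** *Let $0\le w\le2$ and $\int_{B_r}w\le C_Nr$ for $r\ge1$. Suppose $w\le\phi$ in $B_r(x_0)$, with equality at $x_0$.*

*(i) If $r=1$ and $|x_0|+|D^2\phi|\le C_N$, then $-\Delta Kw(x_0)\ge w(x_0)-o(1)$.*

*(ii) If $r=|x_0|/2\ge1$ and $w(x_0)+|D^2\phi|\le C_N|x_0|^{-3}$, then $-\Delta Kw(x_0)\ge w(x_0)-o(1)/|x_0|$.*

*If $\phi$ touches $w$ from below, the corresponding upper bounds hold.*

*Proof.* We have $J_\varepsilon\le C_N(1-s)|z|^{-N-2+2s}$. By scaling, $\int_{|z|>r}J_\varepsilon=(1+o(1))r^{2s-2}$ uniformly for $r\ge1$. As $J_\varepsilon$ is even,
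$$
-\Delta Kw(x_0)\ge(1+o(1))r^{2s-2}w(x_0)-C_N(1-s)\Big(r^2\sup|D^2\phi|+\int_{|z|>r}\frac{w(x_0+z)}{|z|^N}dz\Big).
$$
The bracket is at most $C_N$ in case (i), and at most $C_N/|x_0|$ in case (ii). Finally, $1-r^{2s-2}\le2(1-s)\log r$. $\square$

## 3. The limit problem in infinite dimension

For $U>0$ write $x=(U/\nu+\xi_1,\xi_2,y)$. Near $\xi=0$ the drift $-\nu x$ is a wind of speed $U$ in the direction of decreasing $\xi_1$.

For $s=1$ and $\delta=0$, the stationary equations are $-\Delta p=w$ and $v\cdot\nabla w=mw(1-w)$. For symmetric functions, with $P=U\xi_1+p$, they read
$$
\begin{aligned}
-\Delta_\xi p-p_\sigma-w&=\tfrac2N(\sigma p_{\sigma\sigma}-p_\sigma),\\
-\nabla_\xi P\cdot\nabla_\xi w-mw(1-w)&=\tfrac1N\big(\xi\cdot\nabla_\xi w+2\sigma(1+p_\sigma)w_\sigma\big).
\end{aligned}\tag{3.1}
$$
In this section we take $N=\infty$. The first equation is then a heat equation in which $-\sigma$ is the time. By an orbit of a potential $P$ on $\mathbb R^2$ we mean an integral curve of $-\nabla P$.

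**Definition 2.** A potential $P$ has a *switch* if there are a half-strip $S=[-r_1,\infty)\times[-r_2,r_2]$, a closed disc $\mathcal D$, a constant $c>0$ and a function $\Theta=\xi_2-h(\xi_1)$ with $|h|\le r_2/4$, such that:

- **(S1)** On $S$, $\partial_1P\ge c$ for $\xi_1\ge r_1$, and $\partial_1P\le-c$ for $\xi_1=-r_1$.
- **(S2)** The graph of $h$ is the stable manifold in $S$ of a hyperbolic saddle. On $S$ we have $-\nabla P\cdot\nabla\Theta=\gamma\Theta$, with $\gamma\ge c$ for $|\xi_1|\le r_1$.
- **(S3)** $\nabla\Theta(\xi)\cdot(\xi-\xi')\ge c$ for $\xi\in S$ and $\xi'\in\mathcal D$.
- **(S4)** $-\nabla P$ points strictly inwards on $\partial\mathcal D$. Orbits from $[-r_1,r_1]\times\{r_2\}$ enter the interior of $\mathcal D$. Along orbits from $[-r_1,r_1]\times\{-r_2\}$, $\xi_1\to-\infty$.

Thus the disc lies below the stable manifold, but it is reached from above.

We use the norm $|f|_{\mathcal A}=\sum_{j\in\mathbb Z}\sup_{|\xi_1-j|\le1}|f|$. Given $U$ and $\sigma_2$, put $\lambda=m/(2U)$. Let $\mathcal E$ be the algebra of smooth functions on $\mathbb R^2\times[0,\infty)$ that vanish for $\sigma\ge\sigma_2$ and each of whose derivatives is $O(\Upsilon_C)$ for some $C\ge\lambda$, where
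$$\Upsilon_C=(1+|\xi|)^C(e^{-\lambda\xi_1}+e^{-C\xi_1}).$$

**Proposition 1.** *There are $U,R,c>0$, levels $0<\sigma_1<\sigma_2$, a compact interval $I\subset(\sigma_1,\sigma_2)$, and a solution $p_0,w_0\in\mathcal E$ of (3.1) with $N=\infty$, such that $P_0=U\xi_1+p_0$ and $w_0$ satisfy:*

**(a)** *$0\le w_0<1$, $w_0=0$ for $\sigma\notin I$, and $(w_0/(1-w_0))^{1/m}$ is smooth. Also $w_0+|\nabla_\xi w_0|\le Ce^{-\lambda\xi_1}$, and $p_0$ is bounded. Each $\xi$-derivative of positive order of $p_0$ and $w_0$ is bounded in $\mathcal A$, uniformly in $\sigma$.*

**(b)** *$\partial_1P_0-|\partial_2P_0|\ge c$ for $|\xi|\ge R$. For $\sigma\in[\sigma_1,\sigma_2]$ there is a smooth $Y(\xi,\sigma)$, equal to $\xi_1$ for $|\xi|\ge R$, with $\nabla_\xi P_0\cdot\nabla_\xi Y\ge c$.*

**(c)** *For $\sigma\le\sigma_1/2$ we have $|\partial_\sigma p_0|\le1/2$, and $P_0(\cdot,\sigma)$ has a switch. The data $S,\mathcal D,c$ do not depend on $\sigma$, and $h=h_0(\xi_1,\sigma)$ is smooth with bounded derivatives.*

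*Proof.* **1. A model switch.** On $[-1,\infty)\times[-1,1]$ let $F=f(\xi_1)-\frac12g(\xi_1)\xi_2^2$. Here $f=\xi_1^2/2$ and $g=1$ on $[-1,1]$, $f'>0\ge g'$ on $(0,\infty)$, and $f=\xi_1$, $g=0$ for large $\xi_1$.

Prolong the two unstable half-axes by disjoint simple curves outside this half-strip. The upper curve goes round the left end of the half-strip and stops at $\xi^*=(-3,-3)$. The lower one descends to $\xi_2=-5$ and then runs to the left forever.

Let $F$ decrease strictly along both curves, with zero normal derivative, and let $F=|\xi-\xi^*|^2+\text{const}$ near $\xi^*$. Extend $F$ smoothly so that $F-\xi_1$ has compact support in a square $\mathcal Q=(-R_0,R_0)^2$ on which $|F|<R_0$. Then $F$ has a switch with $h=0$, $r_2=1$, $r_1$ small and $\mathcal D$ a small disc about $\xi^*$.

The switch persists for $F+f_1(\xi_1)+E$ provided that
$$
f_1'\ge0,\quad f_1'\text{ is small in }C^2([-R_0,R_0]),\quad e^{\xi_1^+/2}D^jE\text{ is uniformly small for }1\le j\le3. \tag{3.2}
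$$
Indeed, (S1) and (S4) are stable. The stable manifold theorem gives $h$ near the saddle, and the equation $h'=\partial_2P/\partial_1P$ continues it to the right with $|h|+(1+|\xi_1|)|h'|$ small. This gives (S2) and (S3).

**2. Removing the critical points.** There is an isotopy $\Psi_t$, $0\le t\le1$, starting at the identity and compactly supported in $\mathcal Q$, such that $Z_t=\xi_1\circ\Psi_t$ makes $\|Z_1-F\|_{L^1}$ as small as we wish.

To see this, fill most of $\mathcal Q$ with finitely many small disjoint closed squares. Choose an isotopy that sends their centres to distinct points whose first coordinates are the values of $F$ at the centres. Precede it by an isotopy that shrinks each square sufficiently close to its centre.

We fix first $\vartheta>0$ small and then $\Psi$, so that
$$E_\theta=e^{\theta\Delta}(Z_1-F)+(e^{\theta\Delta}-1)(F-\xi_1)$$
is small in the sense of (3.2) for $\vartheta/2\le\theta\le\vartheta$.

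**3. A path of potentials.** Since $Z_t$ has no critical points, we can take $B$ so large that $Y_t=Z_t-B^{-1}\partial_tZ_t$ satisfies $\nabla Y_t\cdot\nabla Z_t>0$. Let $\varphi\in C_c^\infty(\mathbb R;[0,1])$ equal $1$ on $[-R_1,R_1]$, with $R_1$ large. Put
$$\Lambda_t(z)=z+\int_z^\infty(1-e^{-Bt\varphi}),\qquad\bar Q_t=\Lambda_t(Z_t).$$
As $\Lambda_t$ is affine on $[-R_1,R_1]$, a direct computation gives
$$
g_t:=\partial_t\bar Q_t=\int 1_{\{Y_t<z\}}\,\pi_t(z)\,dz,\qquad \pi_t=B\varphi e^{-Bt\varphi},\qquad\nabla\bar Q_t\cdot\nabla Y_t\ge2c_0>0 . \tag{3.3}
$$
The final potential is $\Lambda_1(\xi_1)+e^{-B}(Z_1-\xi_1)$. Therefore
$$e^Be^{\theta\Delta}\bar Q_1=F+f_1(\xi_1)+E_\theta,\qquad f_1=e^Be^{\theta\Delta}\Lambda_1-\xi_1,$$
and (3.2) holds for $\vartheta/2\le\theta\le\vartheta$ if $R_1$ is large. We reparametrize the path over an interval $[0,t_*]$ so that $\pi_t$ in (3.3) becomes a probability density.

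**4. A controlled equation.** Suppose $\nabla Q$ is bounded and $\nabla Q\cdot\nabla Y_t\ge c_0$. The flow $\Phi$ of $-\nabla Q$ then crosses each level set of $Y_t$ exactly once. For $z\in\operatorname{supp}\varphi$, define $\alpha(\xi)$ by $Y_t(\Phi_{-\alpha}\xi)=z$. Let $\ell(b)=1/(1+e^{-b})$, and for $\mu>0$ and $\chi\in[0,1]$ set
$$W[Q,t,z,\chi]=\ell(m\alpha/\mu+\log\chi).$$
Then $-\mu\nabla Q\cdot\nabla W=mW(1-W)$. We shall solve
$$\partial_tQ=\mu\Delta Q+W[Q,t,z(t),\chi(t)],\qquad Q(0)=\xi_1. \tag{3.4}$$

Let $|q|_k=\|q\|_\infty+\sum_{1\le j\le k}|D^jq|_{\mathcal A}$, and suppose $|Q-\xi_1|_2$ is bounded. An orbit spends a bounded time in each strip $|\xi_1-j|\le1$. Hence $D\Phi$ is bounded for all times, and so are $\nabla\alpha$ and $\alpha+\xi_1$. For fixed $\mu$, uniformly in $t,z,\chi$, it follows that
$$|W|_1\le C,\qquad|W[Q]-W[Q']|_{\mathcal A}\le C|\nabla(Q-Q')|_{\mathcal A}.$$
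For the second bound, differentiate $\alpha[Q]$ along the orbits of $Q'$. Further differentiation of the flow gives $|W|_{k-1}\le C(1+|Q-\xi_1|_k)$ for $k\ge3$, where $C$ depends on $|Q-\xi_1|_{k-1}$.

The heat semigroup gains one derivative in these norms at the cost of a factor $Ct^{-1/2}$. Picard iteration therefore solves (3.4). The solution continues, with all norms $|\cdot|_k$ bounded, as long as $|Q-\xi_1|_2$ is bounded and $\nabla Q\cdot\nabla Y_t$ stays above $c_0$. The same applies to averages of $W$ over $z$.

**5. The averaged equation.** Replace $W$ in (3.4) by
$$W^{av}=\int W[Q,t,z,1]\,\pi_t(z)\,dz=\int\ell'(b)\,g_t(\Phi_{-\mu b/m}\xi)\,db .$$
The identity holds because $\alpha>\theta$ if and only if $Y_t(\Phi_{-\theta}\xi)<z$. In this step constants are independent of $\mu$.

Suppose that $\nabla Q$ is close to $\nabla\bar Q$ and $\mu\|D^2Q\|_\infty\le1/4$. Then $|D\Phi_{-\mu b/m}|\le e^{|b|/4}$. Since $\ell'(b)\le e^{-|b|}$ and $\nabla g_t$ is supported in a bounded range of $\xi_1$, we obtain $|\nabla W^{av}|_{\mathcal A}\le C$. Duhamel's formula gives $|D^2Q|_{\mathcal A}\le C\mu^{-1/2}$.

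This improves the flow estimate to $|D\Phi_{-\mu b/m}-\mathrm{Id}|\le C\mu^{1/2}|b|e^{|b|/4}$. Consequently
$$\|W^{av}-g_t\|_{C^1}+\|Q-\bar Q\|_{C^1}\le C\mu^{1/2}.$$
For small $\mu$ the assumptions are recovered with strict inequality. So the averaged solution $Q^{av}$ exists on $[0,t_*]$.

**6. Oscillating controls.** Fix $\mu$. Choose smooth $z_n(t)$ with $\delta_{z_n(t)}(dz)\,dt\rightharpoonup\pi_t(z)\,dz\,dt$. Choose $\chi_n\in C_c^\infty((0,t_*);[0,1])$ equal to $1$ on $[1/n,t_*-1/n]$, with $\chi_n^{1/m}$ smooth. Then
$$\int_0^te^{\mu(t-t')\Delta}\big(W[Q^{av},t',z_n,\chi_n]-W^{av}\big)dt'\to0$$
in $|\cdot|_1$, uniformly in $t$. Indeed, the integrand is bounded in that norm, and for $\chi=1$ it depends continuously on $(t,t',z)$.

Let $Q_n$ solve (3.4). While $|Q_n-Q^{av}|_2$ is small, Step 4 and Gronwall's lemma show that $|Q_n-Q^{av}|_3$ is bounded and $|Q_n-Q^{av}|_1\to0$. By interpolation, $|Q_n-Q^{av}|_2\to0$. For large $n$ we thus get a solution $Q=Q_n$ on $[0,t_*]$ with $\|Q-\bar Q\|_{C^1}\le C\mu^{1/2}$.

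For large $\xi_1$ we have $\alpha\le C-\xi_1/2$. Hence $W\le Ce^{-\xi_1}$ and $0\le Q-\xi_1\le Ce^{-\xi_1}$, uniformly in $\mu\le1/2$ and $n$. Therefore
$$|Q-\bar Q|\le C\mu^{1/4}e^{-\xi_1^+/2}. \tag{3.5}$$

**7. Conclusion.** Continue $Q$ with $W=0$ for $t\ge t_*$. Put
$$\sigma_1=\vartheta/\mu,\quad\sigma_2=\sigma_1+t_*,\quad U=\sqrt\mu,\quad(P_0,w_0)(\xi,\sigma)=(Q,W)(\sqrt\mu\,\xi,\sigma_2-\sigma).$$
This solves (3.1) with $N=\infty$.

For $\sigma\le\sigma_1/2$, the potential is a dilate of $e^{\theta\Delta}Q(t_*)$ with $\theta\in[\vartheta/2,\vartheta]$. By Step 3 and (3.5), it has a switch if $\mu$ is small. At these levels $\partial_\sigma p_0=-\mu\Delta Q=O(\mu)$. This proves (c). Property (b) follows from (3.3), the closeness of $\nabla Q$ to $\nabla\bar Q$, and the form of $\bar Q$ outside $\mathcal Q$. The bounds in (a) follow from Step 4.

It remains to check membership in $\mathcal E$. We have $W=\chi e^{m\alpha/\mu}/(1+\chi e^{m\alpha/\mu})$. Differentiate (3.4) and $-\nabla Q\cdot\nabla\alpha=1$ in $t$. By induction, all derivatives grow at most exponentially to the left. To the right, the derivatives of $\alpha$ are bounded, and those of $p_0$ and $w_0$ decay like $e^{-2\lambda\xi_1}$. $\square$

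We enlarge $R$ so that $\mathcal D\subset\{|\xi|<R\}$ and $w_0\le1/4$ for $\xi_1\ge R$.

## 4. An approximate profile

We shall only be able to bound the force exerted by the trap from below by a negative power of $N$. We therefore need (3.1) to high order.

**Lemma 2.** *The pair $(p_0,w_0)$ extends to a formal solution $\sum N^{-j}(p_j,w_j)$ of (3.1) with $p_j,w_j\in\mathcal E$. For $j\ge1$, $w_j$ vanishes for $\sigma\notin I$ and on $\{\xi_1=R\}$.*

*For $\sigma\le\sigma_1/2$, the function $h_0$ extends to a series $\sum N^{-j}h_j(\xi_1,\sigma)$ whose graph is formally invariant under the corresponding velocity field. The $h_j$ and their derivatives grow at most polynomially.*

*Proof.* At order $j$ we must solve
$$-\Delta_\xi p_j-\partial_\sigma p_j=w_j+F_j,\qquad-\nabla_\xi P_0\cdot\nabla_\xi w_j-m(1-2w_0)w_j=\nabla_\xi p_j\cdot\nabla_\xi w_0+F_j',$$
where $F_j,F_j'\in\mathcal E$ are known and $F'_j=0$ for $\sigma\notin I$.

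Integrate the second equation along orbits, starting from $\{\xi_1=R\}$. This operation is bounded on $C^k_\xi$ with weight $\Upsilon_C$ when $C$ is large. To the right, the integrating factor decays at rate $m>\lambda U$ and $D^2_\xi P_0$ is integrable along orbits. To the left, the coefficients are bounded and the speed is at least $c$, so the factor $e^{-C\xi_1}$ dominates.

Duhamel's formula turns the first equation into a linear Volterra equation in $\sigma$ for $\nabla_\xi p_j$, with kernel $O((\sigma'-\sigma)^{-1/2})$ in this weighted norm. It has a unique solution for each $k$. Derivatives in $\sigma$ are estimated inductively from the two equations.

At order $j$, invariance of the graph reads $\dot h_j=\gamma h_j-f_j$, where $f_j$ is known and the dot denotes the derivative along the orbits on the graph of $h_0$. These orbits converge exponentially to the saddle, where $\gamma\ge c$. The solution $h_j=\int_0^\infty e^{-\int_0^t\gamma}f_j\,dt$ is smooth and has polynomial growth. $\square$

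Let $\hat p,\hat w,\hat h$ be these series truncated at order $\lceil30m\rceil$. From now on
$$L=\log^2N,\qquad\Theta=\xi_2-\hat h(\xi_1,\sigma),$$
and $\delta$ is exponentially small in $N$. Its value is fixed in (4.5).

Choose $c_1>0$ so small that, on $\{\xi_1\ge-2c_1\log N,\ |\xi|\le10L\}$, the finitely many weights $\Upsilon_C$ that occur are at most $N^{1/10}e^{-\lambda\xi_1^+}$. Let $\psi(\xi)$ be a cutoff supported in that set, with bounded derivatives, and equal to $1$ on
$$\mathcal N=\{\xi_1\ge-c_1\log N,\ |\xi|\le9L\}.$$
Define
$$\bar p=\psi\hat p\in C_c^\infty(\mathbb R^N),\qquad\bar w=-\Delta\bar p,\qquad\bar v=-\nabla\bar p-\nu x .$$
Then $|\bar w|\le C$, and $\bar p$ and its derivatives are negligible for $\xi_1\ge L/2$.

On $\mathcal N$, the quantities $\bar w-\hat w$ and $\bar v\cdot\nabla\hat w-m\hat w(1-\hat w)$ are $O(N^{-30m})$. Moreover,
$$|\nabla\hat w|\le Ce^{-\lambda\xi_1^+},\qquad|D^2\bar p|\le|D^2_\xi p_0|+N^{-1/3}, \tag{4.1}$$
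where $|D^2\bar p|$ is the operator norm. The orbits of $\bar v$ in $\mathcal N$ satisfy
$$\dot\xi=-\nabla_\xi P_0+O(N^{-1/2}),\qquad\dot\sigma=-\tfrac{2\sigma}N\big(1+\partial_\sigma p_0+O(N^{-1/2})\big). \tag{4.2}$$
For $\xi\in S$, $\xi_1\le2L$ and $\sigma\le\sigma_1/2$,
$$\bar v\cdot\nabla\Theta=(\gamma+O(N^{-1/2}))\,\Theta+O(N^{-20m}),\qquad|\gamma|\le Ce^{-\lambda\xi_1/2}. \tag{4.3}$$

**The carrier.** Solve $\bar v\cdot\nabla q=q$ from the section $\{\xi_1=R\}$. On the section, take $q=(w_0/(1-w_0))^{1/m}$ times a cutoff that equals $1$ for $|\xi_2|\le6L$ and $0$ for $|\xi_2|\ge7L$. Follow the orbits backwards for all time, and forwards until $\xi_1=-c_1\log N$. Set $q=0$ off these orbits.

For $\xi_1\ge10L$ we have $\bar v=-\nu x$. There, $q$ coincides with a smooth function $\rho^c_\infty\ge0$ that is homogeneous of degree $-a$.

The function $\tilde w=q^m/(1+q^m)$ solves the logistic equation exactly along the orbits of $\bar v$. It is negligible for $\xi_1\ge L/2$, and it equals $\hat w$ on the section for $|\xi_2|\le6L$. The logistic equation is stable backwards from the section. Forwards, it amplifies errors by at most $N^{Cc_1}$. After decreasing $c_1$ we obtain
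$$\tilde w-\hat w\ \text{ is negligible on }\ \{-c_1\log N\le\xi_1\le4L,\ |\xi_2|\le5L\}. \tag{4.4}$$

**The trap and the feed.** Let $0<\sigma_f\ll\sigma_b\ll\min\{1,\sigma_1\}$, independent of $N$, and put
$$\mathcal B=\{\xi\in\mathcal D,\ \sigma\le\sigma_b\},\qquad\mathcal M=N^{-6}A(\sigma_b),\qquad\delta=A(\sigma_f/8)/A(\sigma_b), \tag{4.5}$$
$$\mathcal S=\{\xi_1=L,\ \ N^{-8m}\le-\Theta\le2N^{-8m},\ \ \sigma_f/2\le\sigma\le\sigma_f\}.$$
Take a symmetric cutoff supported in $\mathcal S$ and equal to $1$ on half of its measure. Extend it homogeneously with degree $-a$. Let $\rho_\infty^f$ be the multiple of this extension whose mass in $\{\xi_1\le L\}$ is $\mathcal M$.

The flux of $\rho^f_\infty$ through $\mathcal S$ under the drift $-\nu x$ is $\delta\mathcal M=N^{-6}A(\sigma_f/8)$. Hence $\rho_\infty^f\le1$ for $\xi_1\ge L$.

**The datum.** Let $\zeta$ be a radial cutoff, equal to $1$ on $B_1$ and supported in $B_2$. We take
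$$u_0=\zeta\rho_\infty,\qquad\rho_\infty=\rho_\infty^c+\rho_\infty^f .$$

## 5. A regularized problem

For $\iota\in\{0,1\}$ we solve (2.2) with
$$\rho(\tau_0)=\zeta(e^{\nu\tau_0}x)\big(\psi_c\tilde w^{1/m}+\psi_f\rho^f_\infty\big)+\iota\rho_b .$$
The cutoff $\psi_c(\xi_1)$ rises from $0$ to $1$ on $[-c_1\log N,1-c_1\log N]$, and $\psi_f(\xi_1)$ does so on $[L,L+1]$. The function $\rho_b$ is smooth and symmetric, has values in $[0,1]$, support in $\mathcal B$ and mass $\mathcal M$. It exists because $|\mathcal B|\asymp N^{-1/2}A(\sigma_b)$. The three pieces have disjoint supports, and we name particles after the piece in which they start.

Put $\varpi=N^{-10m}$, $\kappa=20m/c_1$ and $\sigma_*=\min\{\sigma,\Sigma\}$. Define a tolerance $\omega$ and a region $\mathcal K$ by
$$
\omega=\varpi e^{-M\sigma_*}\big(e^{-\kappa(\xi_1-|\xi_2|)}+e^{-\lambda\xi_1}+N^{-2}\big),\qquad
\mathcal K=\{\varpi e^{-M\sigma_*-\kappa(\xi_1-|\xi_2|)}\le\eta\}.
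$$
The remaining parameters are chosen in this order: $\eta,\sigma_b,\sigma_f$ small; $\Sigma,M,N$ large; and finally $s,\varepsilon,\tau_1$.

On $\mathcal K$ we have $\omega\le2\eta$ and $\xi_1-|\xi_2|\ge-\frac23c_1\log N$. So (4.1), (4.2) and (4.4) hold in a unit neighbourhood of $\mathcal K\cap\{\xi_1\le2L\}$. Let
$$b=-\nabla K(w1_{\mathcal B})$$
be the velocity induced by the contents of the trap.

**Proposition 2.** *For large $N$ there are $s_0<1$, $\varepsilon_0>0$ and $\tau_1<0$ such that, for $s>s_0$, $\varepsilon<\varepsilon_0$ and every $\tau_0<\tau_1$, the following hold on $[\tau_0,\tau_1]$:*

**(H1)** *$w\le2$ and $|\nabla p|\le N^{1/4}$.*

**(H2)** *$|v-\bar v-b|\le\omega$ on $\mathcal K$.*

**(H3)** *$\rho=0$ on $\mathcal B$ if $\iota=0$, and $\mathcal M/2\le\int_{\mathcal B}\rho\le2\mathcal M$ if $\iota=1$.*

The proof is by continuity. In Lemmas 3–7 we assume (H1)–(H3) up to the time under consideration.

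**Lemma 3.** *If $\Sigma$ is large, then*
$$\int_{B_r}(w+|\bar w|)\le rA(\Sigma/8)\ \ (r\ge1),\qquad\sigma\ge c|x|\ \text{ on }\operatorname{supp}w\setminus B_{N^2}. \tag{5.1}$$
*Moreover $|\nabla p|\le C$ and $w<2$. With $\phi=\rho_\infty(x)\zeta(e^{\nu\tau}x)$,*
$$|\rho-\phi|\le C_N|x|^{-a-1}. \tag{5.2}$$

*Proof.* By (H1), trajectories satisfy
$$|X(\tau)-e^{-\nu(\tau-\tau')}X(\tau')|\le N^{5/4}\qquad(\tau'\le\tau). \tag{5.3}$$
Mass decays at rate $\delta$, and $\int_{B_r}\rho_\infty$ equals $r^{\delta/\nu}$ times a constant that is at most $C^N/\delta$. Hence
$$\int_{B_r}\rho(\tau)\le C^N+\int_{B_{r+N^{5/4}}}\rho_\infty\le C^Nr .$$
As $w\le2\rho$, the first part of (5.1) follows. The second part follows from (5.3), because $|y|\ge c|x|/\sqrt N$ on $\operatorname{supp}\rho_\infty$. Lemma 9 and (2.4) now give $|\nabla p|\le C$.

For (5.2), use the barriers $\phi_\pm=\phi\pm B_1|x|^{-a-1}$, where $B_1=3r_0^{a+1}$ and $r_0=r_0(N)$ is large. They enclose $\rho$ strictly at time $\tau_0$, and at all times in $B_{r_0}$. They satisfy
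$$(\partial_\tau-\nu x\cdot\nabla-1)\phi_\pm=\pm\nu B_1|x|^{-a-1}.$$
At a first contact point, the derivative of $\rho-\phi_\pm$ along the trajectory is
$$\rho\Delta p+\nabla p\cdot\nabla\phi_\pm\mp\nu B_1|x|^{-a-1}.$$
For large $r_0$, the middle term is at most a quarter of the last in absolute value.

At an upper contact, $\phi_+^m$ touches $w$. Lemma 1(ii) and (2.4) give $\rho\Delta p\le o(1)|x|^{-a-1}$.

At a lower contact $x_0$, convexity shows that $w(x_0)+m\rho(x_0)^{m-1}(\phi_--\rho(x_0))$ touches $w$ from below. Hence $\rho\Delta p\ge-\phi^{m+1}-o(1)|x|^{-a-1}$.

In both cases the last term decides the sign, and contact is impossible. This proves (5.2).

By (5.2), a first point where $w=2$ satisfies $|x|\le C_N$. There, Lemma 1(i) and (2.3) give $\dot w<0$, which is impossible. $\square$

**Lemma 4 (Logistic law).** *Let $X$ be a trajectory, and let $\ell_X$ solve $\dot\ell_X=m\ell_X(1-\ell_X)$ with $\ell_X(\tau_0)=w(X(\tau_0),\tau_0)$. Then*
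$$|w(X(\tau),\tau)-\ell_X(\tau)|\le N^{-20m}$$
*as long as $X$ has spent a time at most $N^2$ in $B_{N^2}$.*

*Proof.* Let $R'=R'(N)$ be very large. Under the pure drift $-\nu x$, the function $\phi$ grows exactly like $e^\tau$. So (5.2) and (5.3) give
$$|w(X)-\ell_X|\le C_N|X|^{-ma-1}\qquad\text{while }|X|\ge R'.$$
It remains to treat an interval that begins at $\tau_0$ or when $X$ enters $B_{R'}$. Its length is at most $T'=a\log R'+C_N$. Put $d=C_NR'^{-ma-1}$, and choose $R'$ so large that $2de^{mT'}\le N^{-20m}$.

By (5.2), $w$ is bounded in $L^2\cap L^\infty$. The semigroup formula then gives, for $|z|\le1$,
$$|v(x+z)-v(x)|\le C_N|z|^{2s-1}\log(2/|z|)\le C_N|z|\log(2/|z|)+o(1).$$

Let $f(l)=ml_+(1-l_+)$ and $0<\theta<d$. Let $l_\pm$ solve $\dot l_\pm=f(l_\pm)\pm\theta$, starting from $\ell_X\pm d$. Consider the barriers
$$\phi_\pm=l_\pm\pm\frac{2|z|^2}{r^2},\qquad z=x-X(\tau),\qquad-\frac{\dot r}r=C_N\log\frac2{\theta r}+3m .$$
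They enclose $w$ at the beginning of the interval if the initial value of $r$ is small, depending only on $N$ and $R'$. This follows from (5.2) or from the Lipschitz bound on $w(\tau_0)$.

At a first contact we have $|z|\le r$, and
$$\frac{|z|^2}{r^2}\log\frac2{|z|}\le\frac{|z|^2}{r^2}\log\frac2{\theta r}+\theta^2 .$$
Using Lemma 1(i), we find along the trajectory through the contact point
$$\pm\tfrac d{d\tau}(\phi_\pm-w)\ge\theta-4C_N\theta^2-o(1).$$
This is positive for small $\theta$, so there is no contact. Since $f'\le m$, we have $|l_\pm-\ell_X|\le2de^{mT'}$, which proves the lemma. $\square$

**Lemma 5.** *No trajectory enters $\mathcal K$ from outside, and no trajectory leaves $\mathcal B$.*

*Proof.* By Lemma 10(i), $|b|$ is small when $\sigma_b$ is small. By (H2) and Proposition 1(b), both $\xi_1$ and $\xi_1-|\xi_2|$ therefore decrease at a rate at least $c$ in $\mathcal K\cap\{|\xi|\ge R\}$. For $\xi_1\ge L$ we use here that $\bar v+\nu x$ is negligible.

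This set contains $\partial\mathcal K$, and (H1) gives $|\dot\sigma_*|\le CN^{-1/4}$. Hence the exponent in the definition of $\mathcal K$ increases strictly on $\partial\mathcal K$.

On the side $\xi\in\partial\mathcal D$ of $\mathcal B$, the velocity points inwards by (S4). On the top $\sigma=\sigma_b$, (4.2), Proposition 1(c) and Lemma 10(ii) give
$$\dot\sigma\le-\frac{\sigma_b}{2N}+CN^{-3/2}<0.\qquad\square$$

**Lemma 6 (The carrier).** *Let $w^c$ be the part of $w$ transported by carrier particles. These particles do not meet $\mathcal B$, and*
$$|w^c-\bar w|\le C_1\omega+O(N^{-20m})\quad\text{on }\mathcal K,$$
*where $C_1$ does not depend on $M$.*

*Proof.* Let $X(\tau)\in\mathcal K$. By Lemma 5, $X$ was in $\mathcal K$ at all earlier times. Let $\bar X$ be the orbit of $\bar v$ with $\bar X(\tau_0)=X(\tau_0)$. Write $\omega=\omega_1+\varpi N^{-2}e^{-M\sigma_*}$.

*The zone $\xi_1\ge L$.* Here $\dot X=-\nu X+O(\omega)$. By the monotonicity found in Lemma 5, $\int\omega_1(X)\,d\tau\le Ce^{M\Sigma}$. Duhamel's formula shows that $X$ stays within a distance independent of $N$ from both $\bar X$ and $e^{-\nu(\tau-\tau_0)}X(\tau_0)$. This has three consequences:

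- By Lemma 4, $w^c$ is negligible in this zone, as is $\bar w$.
- Carrier particles reach $\xi_1=L$ at a level within $O(N^{-1/2})$ of $I$.
- The function $\sigma_*(X)$ is nonincreasing, up to an error $O(N^{-1/2})$.

*The zone $\xi_1\le L$.* At levels in $[\sigma_1,\sigma_2]$ the field $b$ is negligible, by Lemma 10(ii), and $Y$ decreases at a rate at least $c$. Also $|\dot\sigma|\le CN^{-1/4}$. So a trajectory whose level is close to $I$ at one moment in this zone spends a time $O(L)$ there, and its level varies by $O(N^{-1/5})$. It spends a bounded time in $\{|\xi|\le R\}$.

All carrier particles are of this kind, and $\hat w=0$ for $\sigma\notin I$. It is therefore enough to consider such trajectories. For large $N$ they satisfy $e^{-M\sigma_*(X(\tau'))}\le2e^{-M\sigma_*(X(\tau))}$ for $\tau'\le\tau$. Consequently
$$\omega_1(X(\tau'))\le Ce^{-c(\tau-\tau')}\omega_1(X(\tau)),$$
with constants independent of $M$ and $\eta$.

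As long as $|X-\bar X|\le1$,
$$\tfrac d{d\tau}|X-\bar X|\le\Big(-\nu+\sup_{B_1(X)}|D^2\bar p|\Big)|X-\bar X|+2\omega(X).$$
The supremum has a bounded time integral, by (4.1) and Proposition 1(a). Hence
$$|X-\bar X|\le C\big(\omega_1(X)+\varpi N^{-1}e^{-M\sigma_*(X)}\big),$$
which is less than $1$ if $\eta$ is small.

By (5.3), the cutoff $\zeta(e^{\nu\tau_0}\cdot)$ equals $1$ at $X(\tau_0)$ when $\tau_1$ is sufficiently negative. Thus $\ell_X=\tilde w(\bar X)$. Lemma 4 and (4.4) give, up to negligible errors,
$$w^c(X)-\bar w(X)=\hat w(\bar X)-\hat w(X).$$
By (4.1), the right-hand side is at most $Ce^{-\lambda\xi_1^+}|X-\bar X|\le C_1\omega(X)$ in absolute value. $\square$

**Lemma 7 (The feed).** *Within a time $O(L)$ after crossing $\{\xi_1=L\}$, every feed particle*

- *leaves $\mathcal K$ without meeting $\mathcal B$, if $\iota=0$;*
- *enters $\mathcal B$, if $\iota=1$.*

*Until then its level is at least $\sigma_f/4$.*

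*Proof.* Near the feed cone, for $\xi_1\ge L$, we have $\dot X=-\nu X+O(\varpi N^{-2})$. The particle therefore crosses $\{\xi_1=L\}$ within a distance $O(\varpi/N)$ of $\mathcal S$. At that moment $-\Theta\asymp N^{-8m}$. During a further time $O(L)$, its level changes by $O(N^{-1/5})$.

While $\xi\in S$, (H2) and (4.3) give
$$\dot\Theta=(\gamma+O(N^{-1/2}))\,\Theta+b\cdot\nabla\Theta+O(\varpi). \tag{5.4}$$
By (S1), the particle travels to $\xi_1=r_1$ in a time $O(L)$. On the way, $\int|\gamma|\,d\tau\le C$, and $\int|b|\,d\tau\le C\sigma_b^{3/8}$ by Lemma 10(i). Thus $|\Theta|$ stays small and the particle does not leave $S$. The accumulated error is $O(\varpi L)\ll N^{-8m}$.

If $\iota=0$, then $b=0$, and the particle arrives at $\xi_1=r_1$ with $\Theta\le-cN^{-8m}$.

If $\iota=1$, Lemma 10(iii) gives $b\cdot\nabla\Theta\ge0$ throughout. It also gives $b\cdot\nabla\Theta\ge N^{-7m}$ while $r_1\le\xi_1\le r_1+1$, which lasts a time at least $c$. The particle therefore arrives with
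$$\Theta\ge cN^{-7m}-CN^{-8m}\ge N^{-8m}.$$

From then on, (S1) keeps the particle in $|\xi_1|\le r_1$ as long as it is in $S$. There $\gamma\ge c$. By (5.4), $\Theta$ keeps its sign and grows exponentially. After a time $O(\log N)$ the particle leaves $S$, through the lower side if $\iota=0$ and through the upper side if $\iota=1$.

By (S4) and continuous dependence, a bounded time later it is in $\mathcal B$ in the second case. In the first case it reaches $\{\xi_1<-R\}$ without meeting $\mathcal D$, and then leaves $\mathcal K$ in a time $O(\log N)$. $\square$

*Proof of Proposition 2.* We show that each hypothesis improves. For (H1), this is Lemma 3.

*Improvement of (H3).* If $\iota=0$, Lemmas 5–7 show that the compact set $\operatorname{supp}\rho$ is disjoint from $\mathcal B$.

Let $\iota=1$ and $\theta=\tau-\tau_0$. The trap contains its initial particles and all the feed that has crossed $\{\xi_1=L\}$, up to a delay $O(L)$. By homogeneity, the initial mass of this feed is $\mathcal M(e^{\delta(\theta+O(L))}-1)$. Hence
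$$\int_{\mathcal B}\rho=e^{-\delta\theta}\Big(\mathcal M+\mathcal M\big(e^{\delta(\theta+O(L))}-1\big)\Big)=\mathcal M\,(1+O(\delta L)).$$

*Improvement of (H2).* We have $\nabla K\bar w=\nabla\bar p+o(1)$ uniformly. With (2.4), this gives
$$v-\bar v-b=-\nabla K(w1_{\mathcal B^c}-\bar w)+o(1).$$
Let $w^f$ be the part of $w$ transported by feed particles in $\mathcal K\setminus\mathcal B$. Those in $B_{N^2}$ cross $\{\xi_1=L\}$ during a time window of length $O(N\log N)$. Their mass is thus at most $N^2\delta\mathcal M\le A(\sigma_f/8)$, and they lie at levels $\sigma\ge\sigma_f/4$. By Lemma 8, and by (5.1) for the part outside $B_{N^2}$, the field $\nabla Kw^f$ is exponentially small everywhere.

The remainder $f=w1_{\mathcal B^c}-w^f-\bar w$ satisfies $|f|\le C\omega+O(N^{-20m})$ in all of $\mathbb R^N$, with $C$ independent of $M$. On $\mathcal K$ this is Lemma 6. Outside $\mathcal K$ it holds because $f$ is bounded and $\omega\ge\eta$.

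Since $\omega\ge e^{-M\Sigma}N^{-10m-2}$, Lemma 9 gives $|v-\bar v-b|\le\omega/2$ once $M$, then $N$, and then $s,\varepsilon,\tau_1$ have been chosen.

At $\tau=\tau_0$, the bounds (5.1) and the estimates on $w^c$ and $w^f$ hold by construction. So the improved statements hold initially. By continuity in time, they hold on all of $[\tau_0,\tau_1]$. $\square$

## 6. Existence of two weak solutions via approximation

*Proof of Theorem 1.* Fix $N$, $s$, $\tau_1$ and $\iota$, and let $\varepsilon\to0$ and $\tau_0\to-\infty$. On compact $\tau$-intervals the solutions are bounded and have bounded supports, on which the velocity is bounded. So they are weakly equicontinuous in time.

**Compactness.** From (2.3),
$$\frac d{d\tau}\int\rho\log\rho=\int\rho(1+\Delta p)-\delta\int\rho\log\rho.$$
Since $(\rho-\rho')(\rho^m-\rho'^m)\ge|\rho-\rho'|^{m+1}$, we obtain on compact time intervals
$$\iiint J_\varepsilon(z)\,|\rho(x+z)-\rho(x)|^{m+1}\,dz\,dx\,d\tau\le C_N .$$
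For $\varepsilon\le\varepsilon'$ we have $J_\varepsilon\ge J_{\varepsilon'}$ and $\int J_{\varepsilon'}=\varepsilon'^{\,s-1}/\Gamma(s)$. Let $j=J_{\varepsilon'}/\int J_{\varepsilon'}$. Jensen's inequality gives
$$\|\rho-j*\rho\|^{m+1}_{L^{m+1}}\le C_N\,\varepsilon'^{\,1-s}.$$
For fixed $\varepsilon'$, the functions $j*\rho$ are equi-Lipschitz in $(x,\tau)$. A subsequence of the solutions therefore converges almost everywhere, and weakly at every time. Because $s>1/2$, the kernels of $\nabla K$ converge in $L^1_{loc}$, and we may pass to the limit in (2.2).

**Properties of the limit.** Define $u^\iota$ by (2.1). By (5.3), its support lies in $B_3$, so the cutoff of $H$ plays no role. Thus $u^\iota$ solves (1.1) for $t>0$.

Properties (II) and (III) are (H1) and (5.2) in the original variables, and the convergence in $L^q$ follows by dominated convergence. The velocity bound in (II) is integrable at $t=0$. Hence the weak formulation holds with datum $u_0$, and (I) follows. Moreover $\int u^{m+1}\le C_Nt^{-m/\beta}$ with $m<\beta$, so $u\in L^{m+1}(\Omega_T)$.

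For (IV), multiply the regularized equation, written in the original variables, by $qu^{q-1}$. The operator $K$ contributes a nonnegative double integral, to which Fatou's lemma applies. The term containing $H$ converges. In the limit we get the $L^q$ inequality with dissipation $(q-1)\langle(-\Delta)^{1-s}u^m,u^q\rangle$. The Stroock–Varopoulos inequality [NV, Corollary 1],
$$\langle(-\Delta)^{1-s}u^m,u^q\rangle\ge\frac{4mq}{(m+q)^2}\big\|(-\Delta)^{\frac{1-s}2}u^{\frac{m+q}2}\big\|_2^2,$$
then gives (IV).

**The solutions differ.** Property (H3) passes to the limit at every time. Thus $u^0(t)$ has no mass in $e^{\nu\tau}\mathcal B$, while $u^1(t)$ has mass at least $e^{\delta\tau}\mathcal M/2$ there.

This proves the theorem for $T=e^{\beta\tau_1}/\beta$. The scaling $u\mapsto ku(x,k^mt)$ gives every $T$. $\square$

## 7. Appendix

We collect the potential estimates used above. They rest on the dimension-free inequality
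$$|\nabla e^{r\Delta}f|\le(2r)^{-1/2}(e^{r\Delta}f^2)^{1/2}, \tag{7.1}$$
which follows from the Cauchy–Schwarz inequality.

**Lemma 8.** *Let $f$ be symmetric with $|f|\le C$, and suppose*
$$\mathfrak m(x):=\sqrt N\int\frac{|f(x')|\,dx'}{A(\max\{\sigma(x),\sigma(x')\})}\le1 .$$
*Then $|\nabla Kf(x)|\le C\mathfrak m(x)^{1/4}$.*

*Proof.* Let $G_r'$ be the heat kernel of $\mathbb R^{N-2}$. Apply the divergence theorem to $G_r'(y-y')\,y'/|y'|$ outside a sphere centred at the origin. This shows that the integral of $G_r'(y-\cdot)$ over the sphere is at most $\int|\nabla G'_r|\le\sqrt{N/r}$.

The spherical mean of $G'_r(y-y')$ is symmetric in $|y|$ and $|y'|$, so we may use the larger of the two spheres. The heat kernel in $\xi$ is at most $1/r$. Thus $e^{r\Delta}|f|(x)\le\mathfrak m\,r^{-3/2}$. By (7.1),
$$|\nabla Kf(x)|\le C\int_0^\infty\max\{1,r^{-1/8}\}\,r^{-1/2}\min\{1,\mathfrak m^{1/2}r^{-3/4}\}\,dr\le C\mathfrak m^{1/4}.\qquad\square$$

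**Lemma 9.** *Let $f$ be symmetric with $|f|\le w+|\bar w|\le C$, and assume (5.1). Then $|\nabla Kf|\le C$. If in addition $|f|\le C_1\omega+O(N^{-20m})$, then for large $N$*
$$|\nabla Kf|\le CC_1M^{-3/8}\omega+O(N^{-20m}),$$
*where $C$ does not depend on $M$.*

*Proof.* By (5.1), the set $\{|x'|\ge N^2\}$ contributes to $\mathfrak m$ at most
$$\sqrt N\sum_{2^j\ge N^2/2}2^{j+1}\,\frac{A(\Sigma/8)}{A(c2^j)},$$
which is exponentially small. The mass in $B_{N^2}$ is at most $N^2A(\Sigma/8)$. By Lemma 8, $\nabla Kf(x)$ is exponentially small when $\sigma(x)\ge\Sigma$, and $\nabla K(f1_{\{\sigma>\Sigma\}})$ is exponentially small everywhere.

So let $\sigma(x)\le\Sigma$ and $f_1=f1_{\{\sigma\le\Sigma\}}$. We have $e^{r\Delta}f_1^2\le N^C(e\Sigma/(8r))^{N/2}$, so the times $r\ge\Sigma$ contribute an exponentially small amount. By (7.1), the times $r\le\Sigma$ contribute at most $C$.

For the weighted bound, note that for $r,\sigma\le\Sigma$ and large $N$,
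$$e^{r\Delta_y}e^{-2M\sigma}=\Big(1+\frac{4Mr}N\Big)^{-\frac{N-2}2}\exp\Big(-\frac{2M\sigma}{1+4Mr/N}\Big)\le2e^{-2Mr}e^{-2M\sigma}.$$
The $\xi$-dependent factor of $\omega$ has a Lipschitz logarithm, so $e^{r\Delta_\xi}$ increases its square by at most a factor $C(\kappa,\lambda,\Sigma)$. Therefore
$$(e^{r\Delta}f_1^2)^{1/2}\le CC_1e^{-Mr}\omega+O(N^{-20m}).$$
We conclude by (7.1) and $\int_0^\infty r^{-5/8}e^{-Mr}dr=CM^{-3/8}$. $\square$

**Lemma 10.** *Let $w=\rho^m\le2$ be symmetric, with $\int_{\mathcal B}\rho\le2\mathcal M$, and let $b=-\nabla K(w1_{\mathcal B})$. With the parameters chosen in the order of Section 5, the following hold.*

*(i) $|b|\le C\sigma_b^{3/8}e^{-\operatorname{dist}(\xi,\mathcal D)^2}+e^{-cN}$, with $C$ independent of $\sigma_b$.*

*(ii) $|b|\le N^{-1}$ for $\sigma\ge\sigma_b$, and $|b|\le e^{-cN}$ for $\sigma\ge2\sigma_b$.*

*(iii) $b\cdot\nabla\Theta\ge0$ for $\xi\in S$, $\xi_1\le2L$ and $\sigma\le2\sigma_f$. If moreover $\xi_1\le r_1+1$ and $\int_{\mathcal B}\rho\ge\mathcal M/2$, then $b\cdot\nabla\Theta\ge N^{-7m}$.*

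*Proof.* Put $d=\operatorname{dist}(\xi,\mathcal D)$. Then
$$e^{r\Delta}(w1_{\mathcal B})^2\le\min\{4e^{-d^2/(4r)},\,N^C(e\sigma_b/r)^{N/2}\}.$$
Use (7.1) with the first bound for $r\le4\sigma_b$ and the second for $r\ge4\sigma_b$. This gives (i). Assertion (ii) follows from Lemma 8 and (4.5).

For (iii), write
$$b(x)=\int_{\mathcal B}(x-x')\,\mathcal G(x-x')\,w(x')\,dx'.$$
Here $\mathcal G>0$, and $\mathcal G(z)=(1+o(1))|S^{N-1}|^{-1}|z|^{-N}$ locally uniformly for $z\ne0$. We have $|(y-y')\cdot\nabla_y\Theta|\le C\sigma_b$. By (S3), it follows that $(x-x')\cdot\nabla\Theta(x)\ge c$ for all $x'\in\mathcal B$. This proves that $b\cdot\nabla\Theta\ge0$.

Now let $\xi_1\le r_1+1$ and $\sigma(x')\in[\sigma_b/2,\sigma_b]$, and put $d=|\xi-\xi'|\le C$. Let $V(y)$ be the mean of $(d^2+|y-y'|^2)^{-N/2}$ over the sphere of radius $|y'|$. For $z\in\mathbb R^{N-2}$,
$$\Delta(d^2+|z|^2)^{-N/2}=N\,\frac{4|z|^2-(N-2)d^2}{(d^2+|z|^2)^2}\,(d^2+|z|^2)^{-N/2}.$$
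On the ball $|y|^2\le4N\sigma_f$ we have $|y-y'|^2\ge N\sigma_b/4$, and hence $|\Delta V|\le C(\sigma_b)V$. Since $V$ is radial, $|V-V(0)|\le C(\sigma_b)\,\sigma_f\sup V$ on this ball. For small $\sigma_f$ we obtain
$$V\ge\tfrac12V(0)\ge c\,(2N\sigma_b)^{-N/2}.$$
So the spherical mean of $\mathcal G$ is at least $cN^{-1/2}/A(\sigma_b)$.

The part of $\mathcal B$ with $\sigma\le\sigma_b/2$ has a volume exponentially smaller than $\mathcal M$. By Jensen's inequality,
$$\int_{\mathcal B\cap\{\sigma\ge\sigma_b/2\}}w\ge|\mathcal B|\Big(\frac{\mathcal M}{4|\mathcal B|}\Big)^m\ge cN^{-\frac12-\frac{11m}2}A(\sigma_b).$$
Altogether, $b\cdot\nabla\Theta\ge cN^{-1-11m/2}\ge N^{-7m}$. $\square$

## Comments and related problems

- The datum belongs to $L^q$ only for $q<1+\delta$, and $\delta$ is exponentially small in $N$. The proof needs this, because a very thin feed must make up for the mass that the trap loses at rate $\delta$. Uniqueness for bounded data, or for data of finite energy, is not decided here.

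- We have not estimated $N_0$ or $s_0$. The large dimension makes the pressure act almost only from higher levels to lower ones, so that the trap does not disturb the carrier. The argument says nothing about $N=2,3$ or about small $s$.

- The solutions are bounded at time $T$. In a ball, and in the whole space when $m=1$, they can be continued for all times by the existence theorems of [NV] and [CV].

- The proof applies without change to any smooth bounded domain that contains the origin and is invariant under rotations of the last $N-2$ variables.

- By Theorem 1, nonnegativity, conservation of mass, the smoothing effect and the inequalities (IV) do not select a solution. It would be interesting to know whether vanishing viscosity does.

## References

[ABC] D. Albritton, E. Brué, M. Colombo, Non-uniqueness of Leray solutions of the forced Navier–Stokes equations, *Ann. of Math.* 196 (2022).

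[BIK] P. Biler, C. Imbert, G. Karch, The nonlocal porous medium equation: Barenblatt profiles and other weak solutions, *Arch. Ration. Mech. Anal.* 215 (2015).

[BKM] P. Biler, G. Karch, R. Monneau, Nonlinear diffusion of dislocation density and self-similar solutions, *Comm. Math. Phys.* 294 (2010).

[BLL] A. Bertozzi, T. Laurent, F. Léger, Aggregation and spreading via the Newtonian potential: the dynamics of patch solutions, *Math. Models Methods Appl. Sci.* 22 (2012).

[CSV] L. Caffarelli, F. Soria, J. L. Vázquez, Regularity of solutions of the fractional porous medium flow, *J. Eur. Math. Soc.* 15 (2013).

[CV] L. Caffarelli, J. L. Vázquez, Nonlinear porous medium flow with fractional potential pressure, *Arch. Ration. Mech. Anal.* 202 (2011).

[Da] B. Davey, Parabolic theory as a high-dimensional limit of elliptic theory, *Arch. Ration. Mech. Anal.* 228 (2018).

[Dam] J. Damon, Local Morse theory for solutions to the heat equation and Gaussian blurring, *J. Differential Equations* 115 (1995).

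[Du] M. Duerinckx, Mean-field limits for some Riesz interaction gradient flows, *SIAM J. Math. Anal.* 48 (2016).

[Il] T. Ilmanen, Lectures on mean curvature flow and related equations, arXiv:2601.21952.

[JQWZ] N. Jiang, Z. Qiao, J. Wu, J. Zhang, Quantitative mean-field limits for repulsive Coulomb flows at bounded density and Riesz weak–strong stability, arXiv:2608.16655.

[JS] H. Jia, V. Šverák, Are the incompressible 3d Navier–Stokes equations locally ill-posed in the natural energy space?, *J. Funct. Anal.* 268 (2015).

[LP] E. Luongo, U. Pappalettera, Spectral instability and non-uniqueness for the Keller–Segel system, arXiv:2605.13592.

[LZ] F. Lin, P. Zhang, On the hydrodynamic limit of Ginzburg–Landau vortices, *Discrete Contin. Dyn. Syst.* 6 (2000).

[MB] A. Majda, A. Bertozzi, *Vorticity and Incompressible Flow*, Cambridge University Press, 2002.

[NV] Q.-H. Nguyen, J. L. Vázquez, Porous medium equation with nonlocal pressure in a bounded domain, *Comm. Partial Differential Equations* 43 (2018).

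[Pe] G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.

[STV] D. Stan, F. del Teso, J. L. Vázquez, Existence of weak solutions for a general porous medium equation with nonlocal pressure, *Arch. Ration. Mech. Anal.* 233 (2019).

[SV] S. Serfaty, J. L. Vázquez, A mean field equation as limit of nonlinear diffusions with fractional Laplacian operators, *Calc. Var. Partial Differential Equations* 49 (2014).

[TGJ] F. del Teso, D. Gómez-Castro, E. R. Jakobsen, Finite-volume schemes for the porous-medium equation with non-local pressure, arXiv:2612.10132.

[Vi] M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Part I, arXiv:1805.09426.

[Yo] L. C. Young, *Lectures on the Calculus of Variations and Optimal Control Theory*, Saunders, 1969.

**Keywords.** Nonlocal porous medium equation, fractional pressure, non-uniqueness, self-similar variables.

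**Mathematics Subject Classification.** 35R11, 35K65, 35A02.
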